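\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}

\def\C{{\mathbf C}}
\def\P{{\mathbf P}}
\def\Q{{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\N{{\mathbf N}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\id}{id}
\newcommand{\Div}{\mathsf{Div}}
\newcommand{\Pop}{\mathsf{Pop}}
\newcommand{\Push}{\mathsf{Push}}
\newcommand{\Test}{\mathsf{Test}}
\newcommand{\Wait}{\mathsf{Wait}}
\newcommand{\start}{\mathrm{start}}
\newcommand{\halt}{\mathrm{halt}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Stabilization is undecidable in dimension three]{Algebraic stabilization is undecidable\\ in dimension three}
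\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every birational self-map of a surface becomes algebraically stable after finitely many blow-ups. We show that in dimension three no algorithm can tell whether a stable model exists. To each recursively enumerable set $W$ we attach a one-parameter family of birational self-maps of $\P^3$. Its $n$th member is stable, in every codimension, on a smooth model dominating $\P^3$ if $n\in W$, and has transcendental first and second dynamical degrees if $n\notin W$. It follows that the existence of a $k$-stable model is undecidable on $\P^d$ whenever $d\geq 3$ and $0<k<d$. We also prove that the dynamical degrees of birational self-maps of $\P^3$ generate a field of infinite transcendence degree.
\end{abstract}

\maketitle

\section*{Introduction}

A dominant rational self-map $f$ of a complex projective variety $X$ is called \emph{$k$-stable} if $(f^n)^*=(f^*)^n$ on $H^{2k}(X)$ for all $n\geq 1$, see \cite{S, LW}. The degrees $\deg_k(f^n)$ of such a map satisfy a linear recurrence, and its \emph{dynamical degree} $\lambda_k(f)=\lim\deg_k(f^n)^{1/n}$ is an algebraic number. The \emph{stabilization problem} asks when $f$, or an iterate of $f$, is $k$-stable on some model. By a \emph{model} we mean a projective variety birational to $X$ with at worst quotient singularities.

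Diller and Favre \cite{DF} proved that a birational surface map is always $1$-stable on a suitable blow-up, and Favre and Jonsson \cite{FJ} stabilized an iterate of any polynomial map of $\C^2$. For monomial maps the answer depends on the eigenvalues of the matrix of exponents \cite{Fa, HP, JW, LW}. Lin and Wulcan \cite{LW} showed that an iterate of a monomial map has a $k$-stable model if
\begin{equation}\label{gap}
\lambda_k^2>\lambda_{k-1}\lambda_{k+1},
\end{equation}
and asked whether the same holds for all maps. Condition \eqref{gap} does force $\deg_k(f^n)$ to be asymptotic to a multiple of $\lambda_k^n$, see \cite{BFJ, DaF, Hu}. Nevertheless the answer is negative, since Bell, Diller, and Jonsson \cite{BDJ} found surface maps with transcendental $\lambda_1$. This leaves the problem of finding the right criterion. Our main result shows that there is no effective one, already for birational maps of $\P^3$.

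\begin{thmA}
Let $W\subset\N$ be a recursively enumerable set. There is a family $(f_c)_{c\in\Z}$ of birational self-maps of $\P^3$, given by formulas with coefficients in $\Q[c]$, such that for every $n\in\N$ the map $f=f_{2^n}$ satisfies $\lambda_1(f)=\lambda_2(f)>1$ and the following holds.
\begin{enumerate}
\item[(a)] If $n\in W$, there are a smooth projective threefold $X$ and a birational morphism $X\to\P^3$ such that $f$ lifts to a map of $X$ that is both $1$-stable and $2$-stable.
\item[(b)] If $n\notin W$, then $\lambda_1(f)$ is transcendental. In particular no iterate of $f$ is $1$-stable or $2$-stable on any model.
\end{enumerate}
\end{thmA}

These maps have bounded degree, and they satisfy \eqref{gap} for $k=1$ and $k=2$. The two alternatives are far enough apart that the usual versions of the stabilization problem are all settled at once.

\begin{corB}
Fix $d\geq3$ and $1\leq k\leq d-1$. For none of the following questions is there an algorithm that answers it for every birational self-map $F$ of $\P^d$ defined over $\Q$.
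\begin{enumerate}
\item[(a)] Is $F$ $k$-stable on some smooth model?
\item[(b)] Is some iterate of $F$ $k$-stable on some model?
\item[(c)] Is $\lambda_k(F)$ algebraic?
\end{enumerate}
For $d=3$ it is also undecidable whether $\deg_k(F^n)$ satisfies a linear recurrence.
\end{corB}

The bound $d\geq 3$ is optimal, since for $d=2$ the answer to (a), (b), and (c) is always yes by \cite{DF}. Corollary~B should also be compared with the theorem of Xie \cite{X} that dynamical degrees can be computed to any given precision.

The same construction produces a large supply of transcendental dynamical degrees.

\begin{thmC}
For every $m\geq1$ there are $m$ birational self-maps of $\P^3$, defined over $\Q$, whose first dynamical degrees are algebraically independent over $\Q$.
\end{thmC}

\smallskip

The first birational maps with transcendental $\lambda_1$ are due to Bell, Diller, Jonsson, and Krieger \cite{BDJK}. They asked whether all intermediate dynamical degrees of a birational map of $\P^d$ can be transcendental, and Sugimoto \cite{Su} gave examples for $d\geq6$. The proof of Corollary~B gives examples for every $d\geq3$. The transcendence proofs in \cite{BDJ,BDJK} rest on deep results in Diophantine approximation, whereas we need only Liouville's method. Other maps without stable models appear in \cite{Bi,Ku}. Piecewise affine maps have long been known to simulate Turing machines \cite{Mo,KCG}, and Bell \cite{Be} recently showed that it is undecidable whether the orbit of one subvariety meets another, for a map of affine $19$-space. We do not know whether the stabilization problem is decidable for non-invertible maps of $\P^2$.

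Let us describe the proofs. We use coordinates $(x,y,s)$ and consider divisorial valuations along which $s$ has a pole and
\[
x=ps^2+as+O(1),\qquad y=qs^2+bs+O(1).
\]
We think of $(p,q)$ as the state of a machine and of $a,b\in\Z$ as its counters. A H\'enon map with suitably placed poles can change these four integers and can test whether a counter vanishes. A composition of such maps therefore runs any reversible two-counter machine. One more factor sends a plane to the initial configuration, and an attracting curve at infinity absorbs the remaining contracted divisors. If the machine halts, we blow up the finitely many configurations it visits and obtain a stable model. If it does not, $\lambda_1$ is determined by a power series that records when a counter vanishes, and we program the machine so that this series has very long gaps.

Several ingredients are borrowed. The reversible machines are built as in Bennett \cite{Ben} and Morita \cite{Mor}. Valuations were brought to the stabilization problem in \cite{FJ}, and non-archimedean dynamics along a degenerate fiber is used in \cite{Bi}. Our computation of degrees by counting zeros and poles is related to Halburd's method \cite{Ha}, and it leads to a power series equation of the kind introduced in \cite{BDJ}.

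\section{Places and stability}

Let $X$ be a smooth complex projective variety. A \emph{place} is a valuation $v=\ord_E$ of $\C(X)$, where $E$ is a prime divisor on some normal variety birational to $X$. Its \emph{center} is the image of $E$ in $X$. We write $|\varphi|=\exp(-v(\varphi))$. If $|\varphi|\leq1$, then $\varphi$ has a \emph{residue} $\bar\varphi\in\C(E)$. A birational self-map $f$ of $X$ permutes the places by the rule $f(v)(\varphi)=v(\varphi\circ f)$.

The following lemma is a standard criterion for stability, cf.\ \cite{S}, phrased in terms of places.

\begin{lma}\label{criterion}
Let $f$ be a birational self-map of a smooth projective rational variety $X$.
\begin{enumerate}
\item[(a)] Let $z\in X$ be a closed point and let $U\subset X$ be a locally closed affine subvariety. If $f(v)$ is centered in $U$ for every place $v$ with center $z$, then $f$ is regular at $z$.
\item[(b)] Let $\mathcal V$ be a set of places that contains $\ord_E$ for every prime divisor $E\subset X$. Assume that $f(\mathcal V)\subset\mathcal V$ and that $f$ is regular at the generic point of the center of each $v\in\mathcal V$. Then $f$ is $1$-stable.
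\end{enumerate}
\end{lma}

\begin{proof}
(a) Every closed point of the graph of $f$ is the center of a place. Hence the fiber of the graph over $z$ is a complete subvariety of $U$. It is therefore finite, and Zariski's main theorem applies.

(b) For a divisor $D$, let $v(D)$ be the value of $v$ on a local equation of $D$ at the center of $v$. The coefficient of $E$ in $(f^n)^*D$ is $v(D)$, where $v=f^n(\ord_E)$. Since $v\in\mathcal V$, we have $v(f^*D)=f(v)(D)$. Thus $(f^n)^*f^*D=(f^{n+1})^*D$. Finally, $H^2(X)$ is spanned by divisors.
\end{proof}

\begin{lma}\label{algebraic}
If an iterate $f^\ell$ is $k$-stable on some model, then $\lambda_k(f)$ is algebraic.
\end{lma}

\begin{proof}
We argue as in \cite[Section~6]{LW}. Let $L$ be an ample class on the model, and let $d$ be the dimension. By the Cayley--Hamilton theorem, the numbers $(f^{\ell n})^*L^k\cdot L^{d-k}$ satisfy a linear recurrence over $\Q$. Their exponential growth rate is thus the modulus of an algebraic number. It equals $\lambda_k(f)^\ell$, since dynamical degrees are birational invariants \cite{DS, Da}.
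\end{proof}

\section{Counter machines}

\subsection{Reversible machines}

A \emph{machine} consists of finitely many integer variables, called \emph{counters}, and a finite directed graph, whose vertices are called \emph{states}. Each edge carries an instruction. This is either a \emph{test}, $a=0$ or $a\neq0$ for a counter $a$, or an \emph{operation} $a\mapsto a+\beta(b)$, where $b$ is another counter and $\beta\in\Z[T]$. The operation is \emph{trivial} if $\beta=0$.

The machine is \emph{deterministic} if two distinct edges leaving the same state always carry the two opposite tests on one counter. A \emph{configuration} is a state together with values of the counters. In a deterministic machine it has at most one \emph{successor}, obtained by following an edge whose test holds or by following an edge and performing its operation. The \emph{inverse} machine is obtained by reversing all edges and replacing each $\beta$ by $-\beta$. A machine is \emph{reversible} if it and its inverse are both deterministic.

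We use one classical fact \cite{Mi}. For every recursively enumerable $W\subset\N$ there is a deterministic machine $\mathcal N$, whose operations add $0$ or $\pm1$ to a counter, with the following property. When it is started in its initial state with $n$ in the first counter and $0$ in the others, its counters remain non-negative. It reaches a distinguished final state, which has no outgoing edge, if $n\in W$, and it runs forever if $n\notin W$.

The next result is a variant of the universality of reversible two-counter machines \cite{Mor}. We give a proof because we need the long intervals in (b).

\begin{prop}\label{machine}
Let $W\subset\N$ be recursively enumerable and let $m\geq1$. There is a reversible machine $\mathcal M_c$ with two counters $a,b$, which depends on $c\in\Z$ only through one operation $a\mapsto a+c$. It has a state $\start$ without incoming edges and a state $\halt$ without outgoing edges. For $c=2^n$, its run $\omega_1,\omega_2,\ldots$ from the configuration $\omega_1=(\start,0,0)$ behaves as follows.
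\begin{enumerate}
\item[(a)] If $n\in W$, the run reaches $\halt$.
\item[(b)] If $n\notin W$, the run is infinite, and infinitely many $\omega_i$ have a vanishing counter. Moreover there is a sequence of intervals $[j,j']$, with $j\to\infty$ and $j'/j^m\to\infty$, such that no counter of $\omega_i$ vanishes for $j\leq i\leq j'$.
\end{enumerate}
\end{prop}

\begin{proof}
We assemble $\mathcal M_c$ from reversible pieces. Each piece has \emph{entries}, which are states without incoming edges, and \emph{exits}, which are states without outgoing edges. Identifying an exit with an entry preserves reversibility. In the diagrams below, dots are auxiliary states, and an operation is denoted by the new value of the counter.

For $g\geq1$ let $\Div_g$ be the reversible machine
\[
\mathrm{in}\xrightarrow{b=0}r_0,\qquad r_i\xrightarrow{a=0}o_i,\qquad
r_i\xrightarrow{a\neq0}\cdot\xrightarrow{a-1}r_{i+1},\qquad
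r_g\xrightarrow{b+1}\cdot\xrightarrow{b\neq0}r_0,
\]
where $0\leq i<g$. For $G\geq 0$ it takes the counters $(gG+i,0)$ to $(0,G)$ and leaves through the exit $o_i$. Attach a copy of the inverse of $\Div_1$ to each exit. The resulting piece $\Pop_g$ takes $(gG+i,0)$ to $(G,0)$ in $O(G+1)$ steps and leaves through its $i$th exit. Its inverse $\Push_g$ takes $(G,0)$, presented at the $i$th entry, to $(gG+i,0)$.

\emph{Step 1: Reversibility.} Let $\mathcal N$ be as above and number its edges $1,2,\ldots$. Fix $g$ larger than $m$ and than the number of edges. Add two counters $\chi,\chi'$. For each state $q$ of $\mathcal N$ take a copy of $\Push_g$ acting on $(\chi,\chi')$, and identify its exit with $q$. If the $i$th edge of $\mathcal N$ ends at $q$, let it end at the $i$th entry of this copy instead. The new machine $\mathcal N'$ is reversible. Let $q_0$ be entry $0$ of the copy attached to the initial state. When started at $q_0$ with $\chi=\chi'=0$, the machine $\mathcal N'$ imitates $\mathcal N$, and it replaces $\chi$ by $g\chi+i$ whenever $\mathcal N$ follows its $i$th edge.

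\emph{Step 2: Two counters.} Assign distinct primes to the counters of $\mathcal N'$, with $2$ for the first counter, $3$ for $\chi$, and $5$ for $\chi'$. Represent their values by $(a,b)=(G,0)$, where $G$ is the product of the corresponding prime powers. Split each state $q$ of $\mathcal N'$ into two states $q^-$ and $q^+$, joined by a trivial edge $q^-\to q^+$. Replace an edge $q\to q'$ that adds $1$, $-1$, or $0$ to the counter with prime $\pi$ by a piece leading from $q^+$ to $q'^-$. We take, respectively, $\Push_\pi$ entered at entry $0$, $\Pop_\pi$ left at exit $0$, or a trivial edge.

For the tests, let $\Test_\pi$ consist of $\Pop_\pi$ and two copies of $\Push_\pi$. Exit $0$ is glued to entry $0$ of the first copy, and each exit $i\neq0$ is glued to entry $i$ of the second. This piece leaves $(G,0)$ unchanged, and its two exits correspond to $\pi\mid G$ and $\pi\nmid G$, that is, to the two tests. If tests on the counter with prime $\pi$ leave $q$, attach one copy of $\Test_\pi$ at $q^+$. If such tests enter $q$, attach one copy of the inverse of $\Test_\pi$, ending at $q^-$. Replace each test edge by a trivial edge from the corresponding exit to the corresponding entry. We obtain a reversible machine that imitates a step of $\mathcal N'$ in $O(G)$ steps.

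\emph{Step 3: Waiting.} Let $\Wait$ be the reversible piece
\[
\mathrm{in}\xrightarrow{b=0}w_1\xrightarrow{b+1}\cdot\xrightarrow{b-a^{3g}}w_2\xrightarrow{b=0}\mathrm{out},\qquad
w_2\xrightarrow{b\neq0}\cdot\xrightarrow{b+a^{3g}}\cdot\xrightarrow{b\neq0}w_1 .
\]
For $G\geq1$ it takes $(G,0)$ to $(G,0)$ in $O(G^{3g})$ steps. On the way it passes through at least $G^{3g}$ consecutive configurations in which no counter vanishes. For each state $q$ of the original machine $\mathcal N$, replace the edge $q^-\to q^+$ by a copy of $\Wait$. Add a state $\start$ with an edge to $q_0^-$ that carries $a\mapsto a+c$. Let $\halt$ be $q^+$, where $q$ is the final state of $\mathcal N$. This defines $\mathcal M_c$, and (a) holds.

Suppose that $n\notin W$. The run is infinite, and $b=0$ whenever a copy of $\Wait$ is entered. Let $\chi_t$ and $G_t$ be the values of $\chi$ and $G$ during the wait that follows the $t$th step of $\mathcal N$. Then $\chi_t/g^t$ has a positive limit and $G_t=3^{\chi_t}\exp(O(t))$. Hence $G_{t-1}^{g}=G_t^{1+o(1)}$. Between the previous wait and this one, $\mathcal N'$ makes $O(\chi_t)$ steps, during which $\chi,\chi'\leq\chi_t$. Imitating them takes at most $\chi_t15^{\chi_t}\exp(O(t))=o(G_t^3)$ steps. Summing over the earlier stages, we see that this wait begins by time $G_t^{3+o(1)}$. It contains $G_t^{3g}$ consecutive configurations without a vanishing counter. Since $g>m$, this proves (b).
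\end{proof}

\subsection{Machines as compositions of shears}

A \emph{register} is a pair $(q,b)\in\Z^2$, consisting of a \emph{label} $q$ and a \emph{counter} $b$. A \emph{rule} is a map $\phi:\Z^2\to\Z^2$ of the form
\[
\phi(q,b)=\begin{cases}(\alpha_0(q),\beta_q(b))&\text{if }b=0,\\ (\alpha_1(q),\beta_q(b))&\text{if }b\neq0,\end{cases}
\]
where $\alpha_0(q),\alpha_1(q)\in\Z$ and $\beta_q\in\Z[T]$ vanish for all but finitely many $q$. On pairs of registers we define
\[
\theta_\phi(\xi,\eta)=(\eta,\phi(\eta)-\xi),\qquad\sigma(\xi,\eta)=(\eta,\xi).
\]
We say that $\theta_\phi$ \emph{reads} the register $\eta$. If $\theta_\phi(\omega)=\omega'$, then $\theta_\phi(\sigma\omega')=\sigma\omega$, and the same register is read in both cases.

If the states of a two-counter machine are points $(p,q)$ of $\Z^2$, we identify a configuration with the pair of registers $((p,a),(q,b))$.

\begin{lma}\label{shears}
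For every reversible two-counter machine with states in $\Z^2$, there are rules $\phi_1,\ldots,\phi_r$, $r\geq2$, such that $\theta_{\phi_r}\circ\cdots\circ\theta_{\phi_1}(\omega)=\omega'$ whenever $\omega'$ is the successor of $\omega$. The labels read during this computation lie in a fixed finite set. Up to sign, every counter read is a counter of $\omega$ or $\omega'$, and both counters of $\omega$ are read. The polynomials in the operations of the machine affect only the polynomials $\beta_q$ of the rules, on which they depend linearly.
\end{lma}

\begin{proof}
The shears $(\xi,\eta)\mapsto(\xi,\eta+\phi(\xi))$ and $(\xi,\eta)\mapsto(\xi+\phi(\eta),\eta)$ equal $\theta_\phi\theta_0^3$ and $\theta_0^3\theta_{-\phi}$, respectively. In each case the four factors read, up to sign, the two registers as they are just before or just after the shear. It therefore suffices to work with shears. The inverse of a shear is a shear.

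Let $Z\subset\Z^2$ be a finite set of pairs of labels and let $\iota:Z\to\Z$ be injective. Three shears that do not change the counters carry each $z\in Z$ to $(\iota(z),\iota(z))$. The first adds a large multiple of $q$ to $p$, after which $p$ determines $z$. The second makes $q$ equal to $\iota(z)$, and the third does the same for $p$.

Number the states $z$ and the edges $\varepsilon$ of the machine by distinct integers $\iota(z)$ and $\iota(\varepsilon)$. First carry each state $z$ to $(2\iota(z),2\iota(z))$. With one shear, add $1$ to $p$ if $z$ tests $b$ and $b=0$. With another, add $1$ to $q$ if $z$ tests $a$ and $a=0$. By determinism, the resulting pairs of labels correspond bijectively to the edges $\varepsilon$ that are to be followed. Carry them to $(\iota(\varepsilon),\iota(\varepsilon))$. Call the composition of all these shears $\Psi$, and let $\Psi'$ be the analogous composition for the inverse machine.

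Now apply $\Psi$, then two shears that perform the operation of $\varepsilon$, if there is one, and then $\Psi'^{-1}$. This takes $\omega$ to $\omega'$. At each moment the labels depend only on $\varepsilon$, and the counters change at most once. The remaining assertions follow.
\end{proof}

\section{H\'enon maps with poles}

In this section $O(1)$ denotes a function of absolute value at most $1$ at the place under consideration.

\subsection{Four kinds of places}

Let $(x,y,s)$ be coordinates on $\C^3\subset\P^3$, and put $t=1/s$, $\hat x=x/s^2$, $\hat y=y/s^2$. Let $X_0\to\P^1$ be the $\P^2$-bundle with affine fiber coordinates $(x,y)$ over $s\neq\infty$ and $(\hat x,\hat y)$ over $s\neq0$. The complement of $\C^3$ in $X_0$ consists of the fiber $F_\infty=\{t=0\}$ and the union $D_\infty$ of the lines at infinity. Let $\Sigma\subset D_\infty$ be the section formed by the points at infinity of the $y$-axes. We distinguish the following places of $\C(x,y,s)$.
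\begin{itemize}
\item A place is \emph{ordinary} if it equals $\ord_\pi$ for an irreducible $\pi\in\C[x,y,s]$.
\item It is \emph{escaped} if $|y|>\max(1,|x|,|s|^2)$, that is, if its center lies in $\Sigma$.
\item It has \emph{type} $\omega=((p,a),(q,b))\in\Z^4$ if $|s|>1$ and the functions
\[
u=x-ps^2-as,\qquad w=y-qs^2-bs
\]
are $O(1)$. It is \emph{generic} of this type if $\bar u,\bar w$ are algebraically independent over $\C$.
\item It is \emph{coarse}, with labels $(p,q)\in\Z^2$, if $|s|>1$ and the functions $(x-ps^2)/s$ and $(y-qs^2)/s$ are $O(1)$ and have algebraically independent residues.
\end{itemize}

\subsection{Realizing a rule}

\begin{prop}\label{henon}
Let $\phi$ be a rule and let $A\subset\Z$ be finite and non-empty. For every large integer $C$ there are an integer $\nu>2$ and coprime polynomials $P,Q\in\Q[y,s]$, with $P$ monic in $y$ of degree $e>C$, such that the birational map
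\[
h(x,y,s)=\bigl(y,\;P(y,s)/Q(y,s)-x,\;s\bigr)
\]
has the following properties at every place $v$. We write $y'=y\circ h$.
\begin{enumerate}
\item[(a)] If $|y|>\max(1,|s|^2)$ and $|y|\geq|x|$, then $h(v)$ is escaped and $|Qy'|=|y|^e$. If in addition $|s|\leq1$, then $|y'|\geq|y|^C$.
\item[(b)] If $|s|>1$, $|x|,|y|\leq|s|^2$, and $|y-qs^2|=|s|^2$ for all $q\in A$, then $h(v)$ is escaped. This applies when $v$ has a type, or is coarse, and its second label is not in $A$.
\item[(c)] If $v$ has type $\omega=((p,a),(q,b))$ with $q\in A$, then $h(v)$ has type $\theta_\phi(\omega)$, and it is generic if $v$ is. Moreover $|Q|=|s|^{\nu-2}$ if $b=0$, and $|Q|=|s|^\nu$ if $b\neq0$.
\item[(d)] If $v$ is coarse with labels $(p,q)$ and $q\in A$, then $h(v)$ is coarse with labels $(q,\alpha_1(q)-p)$.
\item[(e)] If $v=\ord_\pi$ is ordinary and $\pi\nmid Q$, then $h(v)$ is ordinary. If $\pi\mid Q$, then $h(v)$ is escaped and $|Qy'|=1$.
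\end{enumerate}
\end{prop}

\begin{proof}
Put $N=\#A$ and $u_q=y-qs^2$. Let $K\geq 2$ be such that $K\geq2+\deg\beta_q$ for all $q$. For $q\in A$ choose $\ell_q\in\Q[\hat y]$ congruent to $1$ modulo $(\hat y-q)^K$, and to $0$ modulo $(\hat y-q')^K$ for all $q'\in A\setminus\{q\}$. Define
\[
S=\sum_{q\in A}\ell_q(\hat y)\Bigl(\alpha_1(q)s^2+s\beta_q\bigl(s(\hat y-q)\bigr)\Bigr)\in\Q[\hat y,s].
\]
Let $C$ be larger than $2$ and than twice the total degree of $S$, and set
\begin{equation}\label{defR}
R=s^C\prod_{q\in A}(\hat y-q)^C+S+\sum_{q\in A}\frac{\bigl((\alpha_0(q)-\alpha_1(q))s^2+1\bigr)s^2}{s^2+u_q^4},
\end{equation}
\[
Q=s^{C(2N-1)}\prod_{q\in A}(s^2+u_q^4),\qquad P=QR,\qquad\nu=C(2N-1)+8N-4 .
\]
Then $P$ is a polynomial, monic in $y$ of degree $e=(C+4)N$. In particular $s\nmid P$. The other irreducible factors of $Q$ are the distinct polynomials $u_q^2\pm\sqrt{-1}\,s$, and $R$ has a pole along each of them. Hence $P$ and $Q$ are coprime. Since $h$ is an isomorphism from $\{Q(y,s)\neq0\}$ onto $\{Q(x,s)\neq0\}$, (e) follows.

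If $|s|\leq1<|y|$, then $|P|=|y|^e$ and $|Q|\leq|y|^{4N}$. This gives (a) when $|s|\leq1$. From now on assume $|s|>1$.

Suppose that $|\hat y-q|\geq1$ for all $q\in A$. Then the first term of \eqref{defR} is strictly larger than the others, and
\[
|R|=|s|^C\max(1,|\hat y|)^{CN}>\max(|s|^2,|y|).
\]
If $|\hat y|>1$, we also have $|Q|=|s|^{C(2N-1)}|y|^{4N}$, so that $|QR|=|y|^e$. This proves (a) and (b).

Suppose next that $|u_q|\leq|s|$ for some $q\in A$, that is, $|\hat y-q|\leq|s|^{-1}$. The first term of \eqref{defR} is then $O(1)$. By the choice of $K$,
\[
S=\alpha_1(q)s^2+s\beta_q(u_q/s)+O(1).
\]
For $q'\neq q$ we have $|u_{q'}|=|s|^2$, so the term of index $q'$ in the last sum of \eqref{defR} is $O(1)$. The term of index $q$ is $O(1)$ if $|u_q|=|s|$, and it is $(\alpha_0(q)-\alpha_1(q))s^2+O(1)$ if $|u_q|\leq1$. Therefore
\begin{equation}\label{local}
R=\alpha_i(q)s^2+s\beta_q(u_q/s)+O(1),\qquad |Q|=|s|^{\nu-2+2i},
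\end{equation}
where $i=0$ if $|u_q|\leq1$, and $i=1$ if $|u_q|=|s|$.

In (c) we have $u_q=bs+w$, so $i=0$ exactly when $b=0$. By \eqref{local}, $R=q's^2+b's+\rho$, where $(q',b')=\phi(q,b)$ and $\rho\in\C(w,s)$ is $O(1)$. Thus $h(v)$ has type $\theta_\phi(\omega)$, and the pair $(u,w)$ is replaced by $(w,\rho-u)$. If $\bar w$ is transcendental, then the residue field of $v$ on $\C(w,s)$ is $\C(\bar w)$, and it contains $\bar\rho$. Hence genericity is preserved.

In (d) we have $i=1$. If $\bar a,\bar b$ denote the two residues in the definition of a coarse place, then \eqref{local} shows that they are replaced by $\bar b$ and $\beta_q(\bar b)-\bar a$. These are again algebraically independent.
\end{proof}

We need one more map, which moves the coordinate $s$. Let
\[
\kappa(x,y,s)=\Bigl(x,\;y,\;s+\frac1{x-y}\Bigr).
\]

\begin{lma}\label{kick}
\begin{enumerate}
\item[(a)] The map $\kappa$ takes an escaped place to an escaped place with the same center on $X_0$.
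\item[(b)] It preserves the places of type $\omega$, and the generic ones among them, if the two labels of $\omega$ are different.
\item[(c)] It preserves the generic places of type $0$, and the coarse places with any given labels.
\item[(d)] It takes $\ord_{x-y}$ to a place of type $0$ with $\log|s|=1$, and every other ordinary place to an ordinary place.
\end{enumerate}
In \textup{(b)} and \textup{(c)} the value of $|s|$ does not change.
\end{lma}

\begin{proof}
Let $\epsilon=1/(x-y)$. In (a) we have $|\epsilon|=|y|^{-1}<1$. Hence neither $\max(1,|s|)$ nor the image of the center in $\P^1$ changes. In (b) we have $|\epsilon|=|s|^{-2}$, so $u$ and $w$ change by functions of absolute value less than $1$. At a generic place of type $0$ we have $|\epsilon|=1$, and $u=x$, $w=y$ do not change. At a coarse place we have $|\epsilon|\leq|s|^{-1}$, so $x-ps^2$ and $y-qs^2$ change by $O(1)$, and the two residues stay the same. Part (d) holds because $\kappa$ is an automorphism of $\{x\neq y\}\subset\C^3$.
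\end{proof}

\subsection{The maps $f_c$}\label{maps}

Let $\mathcal M_c$ be as in Proposition~\ref{machine}. Number its states by positive integers and place the state $\ell$ at $(0,\ell)\in\Z^2$. Enlarge the machine by adding the states $(\ell,0)$ and $(0,0)$. Add a trivial loop at each $(\ell,0)$ with $\ell\neq\start$, and a trivial edge from $(\start,0)$ to $(0,0)$. The enlarged machine is reversible.

Let $\phi_1,\ldots,\phi_r$ be the rules given by Lemma~\ref{shears} for the enlarged machine. Let $A$ be a finite set containing $0$ and all the labels read. Put $A_1=A\setminus\{\halt\}$, and $A_i=A$ for $i\geq2$. Let $h_i$ be the map that Proposition~\ref{henon} associates with $\phi_i$, $A_i$, and a large integer $C$. We define
\[
H=h_r\circ\cdots\circ h_1,\qquad H'=h_1\circ\cdots\circ h_r,\qquad f=f_c=H'\circ\kappa\circ H .
\]
By Lemma~\ref{shears} and \eqref{defR}, we can choose $A$ and $C$ independently of $c$, and the coefficients of the $h_i$ lie in $\Q[c]$.

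Let $\sigma$ also denote the involution $(x,y,s)\mapsto(y,x,s)$. It conjugates $\kappa$ and each $h_i$ to their inverses. Hence
\begin{equation}\label{reversible}
\sigma\circ f\circ\sigma=f^{-1},
\end{equation}
and so $\lambda_2(f)=\lambda_1(f^{-1})=\lambda_1(f)$. By Proposition~\ref{henon}(a) and Lemma~\ref{kick}(a), the function $y\circ f^j$ has a pole of order at least $C^j$ along $D_\infty$. Thus $\lambda_1(f)\geq C>1$.

Suppose that $\omega'$ is the successor of $\omega$ in the enlarged machine. The first label read is the second label of $\omega$, which is not $\halt$. Hence Proposition~\ref{henon}(c) applies to every factor of $H$, and $H$ takes places of type $\omega$ to places of type $\omega'$. Likewise $H'$ takes places of type $\sigma\omega'$ to places of type $\sigma\omega$, reading the same registers in the opposite order.

Now let $c=2^n$ and let $\omega_1,\omega_2,\ldots$ be the run of $\mathcal M_c$. The state $\start$ occurs only in $\omega_1$. Combining the previous paragraph with Lemma~\ref{kick}, we find that the types change as follows whenever $\omega_{j+1}$ exists:
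\begin{equation}\label{orbit}
\begin{array}{ccccccc}
\omega_j&\xrightarrow{H}&\omega_{j+1}&\xrightarrow{\kappa}&\omega_{j+1}&\xrightarrow{H'}&\omega_{j+1},\\[2pt]
\sigma\omega_{j+1}&\xrightarrow{H}&\sigma\omega_{j+1}&\xrightarrow{\kappa}&\sigma\omega_{j+1}&\xrightarrow{H'}&\sigma\omega_j,\\[2pt]
\sigma\omega_1&\xrightarrow{H}&0&\xrightarrow{\kappa}&0&\xrightarrow{H'}&\omega_1 .
\end{array}
\end{equation}
All arrows preserve genericity. The middle arrow of the last row is asserted only for generic places, and the other arrows hold for all places of the given type. Finally, if the state of $\omega_j$ is $\halt$, then $h_1$ takes every place of type $\omega_j$ to an escaped place, by Proposition~\ref{henon}(b).

\section{The stable model}

\begin{prop}\label{stable}
Let $c=2^n$ with $n\in W$. Then $f$ is $1$-stable and $2$-stable on a threefold $X$ obtained from $X_0$ by finitely many blow-ups of points. Moreover $X$ dominates $\P^3$.
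\end{prop}

\begin{proof}
Let $\omega_1,\ldots,\omega_\tau$ be the run, and let $\Omega$ be the set of all $\omega_j$ and $\sigma\omega_j$. Choose a finite set $B\subset\Z$ that contains $A$, the labels of the elements of $\Omega$, and the numbers $\alpha_1(q)-p$ for $p,q\in A$, where $\alpha_1$ belongs to the rule $\phi_1$.

First blow up the points $(t,\hat x,\hat y)=(0,p,q)$ of $X_0$, for $(p,q)\in B^2$. The exceptional divisor $E_{p,q}$ is given by $t=0$ in a chart with coordinates $t$, $(x-ps^2)/s$, $(y-qs^2)/s$. It is the center of any coarse place with labels $(p,q)$.

Next, for each $\omega=((p,a),(q,b))\in\Omega$, blow up the point $(0,a,b)$ of this chart. The exceptional divisor $E_\omega$ is given by $t=0$ in a chart with coordinates $t,u,w$. Let $U_\omega\cong\C^2$ be the part of $E_\omega$ in this chart. A place has type $\omega$ exactly when it is centered in $U_\omega$, and it is generic of this type exactly when its center is $E_\omega$.

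Call the resulting smooth projective threefold $X$. The blow-ups do not affect $\Sigma$. The map $[1:s:x:y]=[t^2:t:\hat x:\hat y]$ from $X_0$ to $\P^3$ has the single base point $t=\hat x=\hat y=0$, where its base ideal is the maximal ideal. Since $0\in B$, it induces a morphism $X\to\P^3$.

Let $\mathcal V$ consist of the places whose center on $X$ is a divisor, the escaped places, and the places of the types $\omega_1,\ldots,\omega_\tau$. We check the hypotheses of Lemma~\ref{criterion}(b).

Each factor of $f$ takes an escaped place to an escaped place with the same center. A place of type $\omega_j$ is taken by $f$ to a place of type $\omega_{j+1}$ if $j<\tau$. If $j=\tau$, it is taken to a place centered at the point of $\Sigma$ over $s=\infty$. By Lemma~\ref{criterion}(a), $f$ is therefore regular at every point of $\Sigma$ and of each $U_{\omega_j}$. It is also regular at the generic point of every divisor.

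It remains to see that $f(\ord_E)\in\mathcal V$ for each prime divisor $E\subset X$.
\begin{itemize}
\item Suppose that $E$ meets $\C^3$. As we apply the factors of $f$, the place remains ordinary, or it escapes, or $\kappa$ turns it into a place of type $0$. In the last case $f(\ord_E)$ has type $\omega_1$.
\item If $E$ is $D_\infty$ or the strict transform of $F_\infty$, then the place escapes under $h_1$, by parts (a) and (b) of Proposition~\ref{henon}, respectively.
\item If $E=E_{p,q}$, then the place either escapes or remains coarse. In the second case, the last two factors of $f$ read labels $p',q'\in A$. The final labels are then $(q',\alpha_1(q')-p')\in B^2$, so the center of $f(\ord_E)$ is a divisor.
\item If $E=E_\omega$, then by \eqref{orbit} the place $f(\ord_E)$ is escaped or is generic of a type in $\Omega$.
\end{itemize}
Thus $f$ is $1$-stable on $X$.

The involution $\sigma$ is an automorphism of $X$, so by \eqref{reversible} the map $f^{-1}$ is $1$-stable too. The action of $(f^j)^*$ on $H^4(X)$ is Poincar\'e dual to the action of $(f^{-j})^*$ on $H^2(X)$. Hence $f$ is $2$-stable.
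\end{proof}

\section{Degrees of the maps $f_c$}

Throughout this section $c=2^n$ with $n\notin W$, so that the run is infinite.

\subsection{Computing $\lambda_1(f)$}

Fix an ample divisor $L$ on $X_0$, and give each prime divisor $E\subset X_0$ the weight $E\cdot L^2>0$. We apply the factors $h_1,\ldots,h_r,\kappa,h_r,\ldots,h_1,h_1,\ldots$ of the iterates of $f$, one at a time, to all the places $\ord_E$. At each moment we get a weighted family of places, and the sums below are weighted sums over this family. Since principal divisors have degree zero, at every moment
\begin{equation}\label{product}
\sum_v\log|\varphi|_v=0\qquad\text{for all }\varphi\in\C(x,y,s)^* .
\end{equation}

After the first factor, every member of the family is ordinary or escaped, and at least one is escaped. Escaped members remain escaped. An ordinary member remains ordinary or escapes, unless it equals $\ord_{x-y}$ when $\kappa$ is applied. In that case we say that it becomes \emph{active}. By Lemma~\ref{kick}(d) and \eqref{orbit}, an active member has $\log|s|=1$ from then on. It follows the run of the machine and never escapes. At each moment only finitely many members are not ordinary.

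Let $\mu=\sum_{\mathrm{escaped}}\log|y|$. Consider a factor $h$ as in Proposition~\ref{henon}. By parts (a) and (e) of that proposition and by \eqref{product}, it replaces $\mu$ by
\begin{equation}\label{step}
\sum_{\mathrm{escaped}}\bigl(e\log|y|-\log|Q|\bigr)-\sum_{\mathrm{ordinary}}\log|Q|
=e\mu+\sum_{\mathrm{active}}\log|Q| .
\end{equation}
The factor $\kappa$ does not change $\mu$.

Number the applications of $\kappa$ by $i=0,1,2,\ldots$. Let $\mu_i$ be the value of $\mu$ at the $i$th application, and let $\delta_i$ be the weight that becomes active then. Just before $\kappa$ is applied, we have $|x-y|=|y|$ at the escaped members. At the active ones we have $|x-y|=|s|^2$, because their two labels differ. So \eqref{product} gives
\begin{equation}\label{births}
\delta_i=-\sum_{\mathrm{ordinary}}\log|x-y|=\mu_i+2\sum_{j<i}\delta_j .
\end{equation}

Between two applications of $\kappa$ come the $2r$ factors of $H\circ H'$. Let $e_1,\ldots,e_{2r}$ and $\nu_1,\ldots,\nu_{2r}$ be their constants from Proposition~\ref{henon}, in the order of application. Put
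\[
D_l=\prod_{l'>l}e_{l'},\qquad D=\prod_le_l,\qquad \gamma=\sum_lD_l\nu_l .
\]
After the $i$th application of $\kappa$, a member that became active at application $i-j$ passes through the types $0\to\omega_1\to\omega_2$ if $j=0$, and $\omega_{j+1}\to\omega_{j+1}\to\omega_{j+2}$ if $j\geq1$. Let $\epsilon_{lj}=1$ if the $l$th factor reads a zero counter on the way, and let $\epsilon_{lj}=0$ otherwise. By \eqref{step} and Proposition~\ref{henon}(c),
\begin{equation}\label{renewal}
\mu_{i+1}=D\mu_i+\sum_{j=0}^i\gamma_j\delta_{i-j},\qquad\text{where }\ \gamma_j=\sum_{l=1}^{2r}D_l(\nu_l-2\epsilon_{lj}).
\end{equation}
The $\gamma_j$ are integers with $0<\gamma_j\leq\gamma$.

\begin{prop}\label{formula}
The number $1/\lambda_1(f)$ is the unique solution in $(0,1/D)$ of $\Phi(z)=1$, where
\[
\Phi(z)=\frac{2z}{1-z}+\frac z{1-Dz}\sum_{j\geq0}\gamma_jz^j .
\]
\end{prop}

\begin{proof}
The series $\Phi$ has non-negative coefficients, and it increases from $0$ to $\infty$ on $[0,1/D)$. So there is a unique solution $\zeta$. By \eqref{births} and \eqref{renewal},
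\[
\sum_{i\geq0}\delta_iz^i=\frac{\mu_0}{(1-Dz)(1-\Phi(z))}.
\]
Since $\mu_0>0$, this series has radius of convergence $\zeta$.

On the other hand, the right hand side of \eqref{births} equals $\sum_v\log\max(1,|x|,|y|,|s|^2)$, taken just before the $i$th application of $\kappa$. Up to a factor between $1$ and $2$ this is
\[
\sum_v\log\max(1,|x|,|y|,|s|)=(H\circ f^i)^*\mathcal O_{\P^3}(1)\cdot L^2 .
\]
Composing with a fixed birational map, or changing the polarization, changes degrees by a bounded factor \cite{DS,Da}. Hence $\delta_i$ is comparable to $\deg_1(f^i)$, and $\lambda_1(f)=1/\zeta$.
\end{proof}

\subsection{Algebraic independence}

Let $J=\{j:\gamma_j<\gamma\}$. This set is determined by the $\epsilon_{lj}$, so it does not depend on the integer $C$ used to define $f$. By Lemma~\ref{shears}, an index $j\geq1$ lies in $J$ if a counter of $\omega_{j+1}$ vanishes. It does not lie in $J$ if no counter of $\omega_{j+1}$ or $\omega_{j+2}$ vanishes. Thus $J$ is infinite, and Proposition~\ref{machine}(b) provides a sequence of pairs $j<j'$ with
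\begin{equation}\label{gaps}
j\to\infty,\qquad j'/j^m\to\infty,\qquad J\cap[j,j']=\{j'\}.
\end{equation}

\begin{prop}\label{independent}
Let $m$ be as in Proposition~\textup{\ref{machine}}. Let $\Lambda^{(1)}<\cdots<\Lambda^{(m)}$ be the values of $\lambda_1(f)$ for $m$ choices of $C$, assumed distinct. Then these numbers are algebraically independent over $\Q$.
\end{prop}

\begin{proof}
Below, $(j,j')$ runs through the sequence \eqref{gaps}, and $\asymp$ means that the ratio of the two sides stays between two positive constants.

First fix one value of $C$ and write $\Lambda=\lambda_1(f)=1/\zeta$. Let $\Phi_j$ be obtained from $\Phi$ by replacing $\gamma_i$ with $\gamma$ for all $i\geq j$. Then
\[
\Phi_j(\zeta)-1=\frac\zeta{1-D\zeta}\sum_{i\geq j'}(\gamma-\gamma_i)\zeta^i\asymp\zeta^{j'},
\]
because the integers $\gamma-\gamma_i$ lie between $0$ and $\gamma$, and the first of them is positive. On $[0,\zeta]$ we have $2\leq\Phi_j'\leq\Phi_0'(\zeta)$. Hence $\Phi_j=1$ has a solution $1/\Lambda_j\in(0,\zeta)$, and
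\begin{equation}\label{approx}
\Lambda_j-\Lambda\asymp\Lambda^{-j'} .
\end{equation}
The function $(1-z)(1-Dz)(1-\Phi_j(z))$ is a polynomial of degree at most $j+1$ with constant term $1$. Its coefficients are integers, bounded independently of $j$. So $\Lambda_j$ is an algebraic integer of degree at most $j+1$, and its conjugates are bounded independently of $j$.

Now suppose that a non-zero polynomial $T$ with integer coefficients vanishes at the point $(\Lambda^{(1)},\ldots,\Lambda^{(m)})$. Choose $T$ of minimal degree, and let $i$ be the smallest index of a variable that occurs in $T$. By minimality, $\partial_iT$ does not vanish at this point. Put $T_j=T(\Lambda_j^{(1)},\ldots,\Lambda_j^{(m)})$. By \eqref{approx}, the error in the $i$th variable dominates the errors in the later ones. Taylor's formula therefore gives
\[
|T_j|\asymp(\Lambda^{(i)})^{-j'}
\]
for large $j$. In particular $T_j\neq0$. But $T_j$ is an algebraic integer of degree at most $(j+1)^m$, and its conjugates are bounded by a constant $M>1$. Its norm is a non-zero integer, so $|T_j|\geq M^{-(j+1)^m}$. This contradicts $j'/j^m\to\infty$.
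\end{proof}

\section{Proofs of Theorem A, Corollary B, and Theorem C}

\begin{proof}[Proof of Theorem~A]
Apply Proposition~\ref{machine} with $m=1$, and let $f_c$ be the family of Section~\ref{maps}. We saw there that $\lambda_1=\lambda_2>1$. Part (a) is Proposition~\ref{stable}. Part (b) follows from Proposition~\ref{independent} and Lemma~\ref{algebraic}.
\end{proof}

\begin{proof}[Proof of Corollary~B]
Choose $W$ recursively enumerable but not recursive. Put $f=f_{2^n}$, and regard $F=f\times\id$ as a birational self-map of $\C^3\times\C^{d-3}\subset\P^d$. The map $F$ can be computed from $n$.

If $n\in W$, then $f$ is stable in all codimensions on the threefold $X$ of Theorem~A. By the K\"unneth formula, $F$ is $k$-stable on $X\times\P^{d-3}$. So the answer to (a), (b), and (c) is yes. If $d=3$, then $\deg_k(F^j)$ satisfies a linear recurrence, since $X$ dominates $\P^3$.

Suppose that $n\notin W$. On $\P^3\times\P^{d-3}$, the $k$th degree of $F^j$ is a fixed positive linear combination of the numbers $\deg_i(f^j)$ with $0\leq i\leq3$ and $0\leq k-i\leq d-3$. This range contains $i=1$ or $i=2$. Hence $\lambda_k(F)=\lambda_1(f)$, which is transcendental. By Lemma~\ref{algebraic} the answer to (a), (b), and (c) is no. Moreover, the integer sequence $\deg_k(F^j)$ satisfies no linear recurrence, since its growth rate is transcendental.

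An algorithm for any of these questions would therefore decide membership in $W$.
\end{proof}

\begin{proof}[Proof of Theorem~C]
Apply Proposition~\ref{machine} with the given $m$ and $W=\emptyset$, and take $c=1$. Since $\lambda_1(f)\geq C$, we can choose $m$ values of $C$ that give distinct dynamical degrees. These are algebraically independent by Proposition~\ref{independent}.
\end{proof}

\begin{remark}
Stable models can be very large when they exist. If $W$ is not recursive, then no computable function of $n$ bounds, for all $n\in W$, the least Picard number of a smooth model on which $f=f_{2^n}$ is $1$-stable. Indeed, suppose that $f$ is $1$-stable on a smooth model of Picard number at most $\rho$. Then $\lambda_1(f)$ is an algebraic integer of degree at most $\rho$, and its conjugates have modulus at most $\lambda_1(f)\leq\deg_1 f$. Given $\rho$, it thus belongs to a computable finite list. For $n\notin W$ the number $\lambda_1(f)$ is not on this list, and the algorithm of \cite{X} would eventually detect that. A computable bound would therefore make the complement of $W$ recursively enumerable.
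\end{remark}

\end{document}
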